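\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{A K\"ahler group whose cohomology is not a Hodge substructure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth projective surface for which the second cohomology of the fundamental group is not a Hodge substructure of the
second cohomology of the surface. The same is then true for every compact K\"ahler manifold with this fundamental group.
This answers questions of Eyssidieux and of Arapura in the negative.
\end{abstract}

\maketitle

\section{Introduction}

Most of the known restrictions on the fundamental group $G$ of a compact K\"ahler manifold $Y$ start from the fact that
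$H^1(G;\Q)=H^1(Y;\Q)$ carries a Hodge structure. In degree two there is only an inclusion $H^2(G;\Q)\subset H^2(Y;\Q)$. By Hopf's
theorem, its image is the annihilator of the image of the Hurewicz map $\pi_2(Y)\to H_2(Y;\Q)$. Eyssidieux asked whether the spherical
classes span a Hodge substructure, see~\cite[\S4.3]{KPT}. Arapura~\cite{Ara} asked whether the image of $H^*(G)$ in $H^*(Y)$ is a Hodge
substructure and, for algebraic $Y$, whether its $\ell$-adic version is Galois invariant. The answers known so far are positive.
Katzarkov, Pantev and To\"en~\cite{KPT} settled Eyssidieux's question for algebraically good fundamental groups, and
Claudon~\cite{Cl} gave a description of $H^2(G)$ for nilpotent $G$ that exhibits it as a Hodge substructure.

In this paper we show that in general all these questions have negative answers.

\begin{thm}\label{t:main1}
There is a smooth complex projective surface $X$ whose fundamental group $G$ is word hyperbolic and has the following properties.
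\begin{enumerate}
\item For every compact K\"ahler manifold $Y$ with $\pi_1(Y)\cong G$, neither the image of $H^2(G;\Q)\to H^2(Y;\Q)$ nor the image of
$\pi_2(Y)\otimes\Q\to H_2(Y;\Q)$ is a Hodge substructure.
\item For every prime $\ell$ and every finitely generated field $k\subset\C$ over which $X$ is defined, the image of
$H^2(G;\Q_\ell)\to H^2(X;\Q_\ell)=H^2_{\text{\rm\'et}}(X,\Q_\ell)$ is not invariant under $\Aut(\C/k)$.
\end{enumerate}
\end{thm}

The failure in~(1) persists in all finite coverings of $Y$, since these have the same $\pi_2$. Taking products with abelian varieties
gives counterexamples to Arapura's question in every degree $\geq 2$. We make no claim about the higher Hurewicz maps, and we do not
claim that $G$ is torsion-free.

To treat every $Y$ in~(1) we use the Albanese map and cup products, as in Kotschick's classification of K\"ahlerian three-manifold groups~\cite{Kot}. There the small dimension
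of the classifying space forces the Albanese image of any K\"ahler manifold with the given group to be a curve. Naturality of the cup
product then contradicts either the Hard Lefschetz theorem or the evenness of $b_1$. Our group
has the real cohomology of a four-dimensional complex. Its cup product forces three pieces of the Albanese map of $Y$ to have
one-dimensional images, and the parity that goes wrong is that of $b_2^+$. Arguments that constrain a Hodge structure through the
cohomology ring were also developed by Voisin~\cite{Voi}.

The group is obtained from a Deligne--Mostow lattice. A suitable ball quotient contains a totally real two-sphere with four cone points,
and we kill the orbifold fundamental group of this sphere. As that group is generated by torsion, the quotient is still a projective
group. On the other hand, the sphere has positive self-intersection, so killing it lowers $b_2^+$ by one.

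The tools in the construction are known. Real polygons in Deligne--Mostow quotients appear in~\cite{BG,AY}, and the separability argument
goes back to Long~\cite{Long}. Coning off totally geodesic submanifolds with wide collars is due to Mosher--Sageev~\cite{MS} and
Fujiwara--Manning~\cite{FM}; we use it in the form of Gromov's rotating families, following~\cite{DGO}. Panov and Petrunin~\cite{PP}
constructed groups by killing torsion in real hyperbolic lattices. Hu and Wu~\cite{HW} recently constructed projective groups by
changing the orbifold structure of a locally symmetric space along complex divisors. What is new here is the use of a totally real
suborbifold, whose homology class is not a Hodge class.

\section{The proof}

We construct $G$ and $X$ in a sequence of steps and compute the cohomology of $G$. Part~(1) of Theorem~\ref{t:main1} is then deduced from
Theorem~\ref{t:main2} below, and part~(2) is proved in~\ref{ss:alt}. Coefficients are real unless indicated otherwise. We write $B$ for
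the unit ball in $\C^2$, with its invariant metric of sectional curvature between $-4$ and $-1$, and $\HH$ for the upper half-plane.

\subsection{The lattice}

Let $S\subset(\PP^1)^3$ be the closure of $\{(u,v,t)\in(\C^*)^3 : t=uv\}$. This is a smooth toric surface, which contains the
$(u,v)$-plane $\C^2$ as an open subset. Give weight $8$ to each of the six curves in the complement of the torus, and weight $2$ to each
of the curves $u=1$, $v=1$ and $t=1$.

By Deligne and Mostow~\cite[\S10 and Theorem~11.4]{DM}, there is a cocompact lattice $\Gamma\subset PU(2,1)$ with $B/\Gamma=S$, such that
the quotient map $\pi\colon B\to S$ is branched exactly along these nine curves, with the weights as ramification indices. This is the
case $\mu=\frac18(2,2,2,5,5)$ of their theorem. Indeed, if the five points are $x_1,x_2,x_3,0,\infty$, then $u=x_2/x_1$ and $v=x_3/x_2$
identify the space of stable configurations with $S$. There are no strictly semistable configurations, and the positive values of
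$(1-\mu_i-\mu_j)^{-1}$ are $2$ and $8$.

Since $B$ is simply connected, the covering $\pi$ over the complement of the nine curves corresponds to the normal subgroup generated by
the meridians raised to their weights. The same holds locally, so the germs of $\pi$ are determined by the weights.

\subsection{A real quadrilateral}\label{ss:real}

Consider the square $[0,1]^2$ in the $(u,v)$-plane. Its sides lie on branch curves, and the only other branch curve that it meets is
$uv=1$, at the corner $(1,1)$. Near a point of the square other than this corner, take coordinates $a\in\{u,1-u,u-u_0\}$ and
$b\in\{v,1-v,v-v_0\}$ centered at the point, so that the sides through it are given by $a=0$ or $b=0$, with $a\geq0$,
respectively $b\geq 0$, on the square. In suitable coordinates on $B$ we then have
\begin{equation}\label{eq:loc1}
(a,b)=\pi(z_1,z_2)=(z_1^m,z_2^n)\ ,\qquad m,n\in\{1,2,8\}\ .
\end{equation}
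Near $(1,1)$ take $a=-\log u$ and $b=-\log v$. The branch locus is $ab(a+b)=0$, and
\begin{equation}\label{eq:loc2}
(a,b)=\pi(z_1,z_2)=\bigl((z_1^2-z_2^2)^2,\,4z_1^2z_2^2\bigr)\ .
\end{equation}
In fact, \eqref{eq:loc2} is the quotient by the group of order $16$ generated by $z_2\mapsto -z_2$, $z_1\leftrightarrow z_2$ and the
scalar $i$, and it has ramification index $2$ along each of the three lines.

Choose a lift of the open square to $B$. By these local models it extends to a lift $\Pi$ of the closed square. We may choose the
coordinates so that near its boundary points $\Pi$ is a half-plane or a quadrant in $\R^2$ in~\eqref{eq:loc1}, and the sector
$0\leq z_2\leq z_1$ in~\eqref{eq:loc2}.

Complex conjugation on $S$ preserves the weighted curves. It therefore lifts to an antiholomorphic automorphism $\sigma$ of $B$ that
normalizes $\Gamma$ and fixes $\Pi$ pointwise. Interior points of $\Pi$ have trivial stabilizers in $\Gamma$, so $\sigma^2=1$. Thus the
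fixed set of $\sigma$ is a totally geodesic Lagrangian plane $P\supset\Pi$. In the above coordinates, $\sigma$ is the usual conjugation.

All the weights are even. Hence for each side of $\Pi$ there is an involution $r_i\in\Gamma$ fixing it, given locally by changing the
sign of a coordinate or by exchanging the coordinates. It commutes with $\sigma$, and so acts on $P$ as a reflection. We conclude that
$\Pi$ is a geodesic quadrilateral with angles $\pi/2,\pi/2,\pi/2,\pi/4$. By Poincar\'e's theorem it is a fundamental domain for the
action of $W=\langle r_1,\ldots,r_4\rangle$ on $P$. This action is faithful, because $P$ is totally real.

The group $W$ is the full stabilizer of $P$ in $\Gamma$, or equivalently the centralizer of $\sigma$. To see this, let $\gamma P=P$ and
let $x$ be an interior point of $\Pi$. Then $w\gamma x\in\Pi$ for some $w\in W$. As $\pi$ is injective on $\Pi$, we get $w\gamma x=x$,
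and so $w\gamma=1$.

Let $\Delta\subset W$ be the subgroup preserving the orientation of $P$. It is generated by rotations, and
\[
T=P/\Delta
\]
is a two-sphere with cone points of orders $2,2,2,4$. A non-trivial rotation in $\Delta$ with center $x\in P$ has no eigenvalue $1$ on
$T_xB=T_xP\otimes\C$, so $x$ is its only fixed point in $B\cup\partial B$. The other non-trivial elements of $\Delta$ are hyperbolic, and
fix just two points, both in $\partial P$.

\subsection{Maps to curves}\label{ss:curves}

Let $\Lambda$ be the triangle group with $\HH/\Lambda=\PP^1$, with cone points of order $8$ at $0$ and $\infty$, and of order $2$ at $1$.
Let $f$ be one of the maps $u,v,t\colon S\to\PP^1$. The fibers of $f\circ\pi$ over $0$ and $\infty$ are divisible by $8$, and the fiber
over $1$ is divisible by $2$. So $f\circ\pi$ lifts to $\HH$ locally, and therefore globally. We obtain a holomorphic map
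$\tilde f\colon B\to\HH$, equivariant for a homomorphism $\psi_f\colon\Gamma\to\Lambda$.

\begin{lem}\label{l:genus}
The group $\psi_f(W)$ lies in a finite index subgroup $\Lambda_f\subset\Lambda$ such that $\HH/\Lambda_f$ has genus two.
\end{lem}
\begin{proof}
The open square is mapped by $f$ to $(0,1)$, so $\tilde f(\Pi)$ lies in a single lift $I\subset\HH$ of $[0,1]$. Each $\psi_f(r_i)$ has
order at most two and fixes a point of $I$. Only the two endpoints of $I$ have non-trivial stabilizers, and these are cyclic. Thus
$\psi_f(W)$ lies in a subgroup generated by two involutions $s_1,s_2$.

The orbifold covering $z\mapsto z^4$ of $\HH/\Lambda$ is a sphere with six cone points of order two, and its group contains all
involutions of $\Lambda$. Take the double covering branched at four of these points, avoiding those represented by $s_1$ and $s_2$. This
is a torus with four cone points, whose group still contains $s_1$ and $s_2$. Now take a double covering branched at two cone points of the
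torus, again avoiding those represented by $s_1$ and $s_2$. It has genus two.
\end{proof}

We also need a holomorphic two-form. The curve $C\colon y^2=1-x^8$ is mapped to $\PP^1$ by $x^8$, and this is an orbifold covering of
$\HH/\Lambda$ with Galois group $\Z/8\times\Z/2$. The holomorphic form $\alpha=dx/y$ is an eigenvector for this group. Regard $\alpha$ as a
form on $\HH$, and put
\[
\eta=\tilde u^*\alpha\wedge\tilde v^*\alpha\ .
\]
Then $\gamma^*\eta=\chi(\gamma)\eta$ for a character $\chi$ of $\Gamma$ of finite order. On the interior of $\Pi$, the form $\eta$ is a
non-zero constant multiple of
\begin{equation}\label{eq:eta}
(uv)^{-7/8}\bigl((1-u)(1-v)\bigr)^{-1/2}\,du\wedge dv\ .
\end{equation}
By~\eqref{eq:loc1}, $\eta$ does not vanish at the interior points of the sides of $\Pi$. The $r_i$ have Jacobian $-1$ at these points, so
$\chi(r_i)=-1$. It follows that $W\cap\ker\chi=\Delta$. Moreover, $\Pi\cup r_1\Pi$ is a fundamental domain for $\Delta$, and $r_1$ reverses
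both the orientation of $P$ and the sign of $\eta$. Since~\eqref{eq:eta} is positive, we obtain
\begin{equation}\label{eq:period}
\int_T\eta=2\int_\Pi\eta\neq0\ .
\end{equation}

\subsection{Passage to a finite covering}

\begin{lem}\label{l:sep}
For every $R>0$ there is a finite index subgroup $\Gamma'\subset\ker\chi$ such that $\Gamma'\cap W=\Delta$,
$\psi_f(\Gamma')\subset\Lambda_f$ for $f=u,v,t$, and $d(P,\gamma P)\geq R$ for all $\gamma\in\Gamma'\setminus\Delta$.
\end{lem}
\begin{proof}
The set $\Omega=\{\gamma\in\Gamma : d(\Pi,\gamma\Pi)\leq R\}$ is finite. For $\gamma\in\Omega\setminus W$, the element
$\gamma^{-1}\sigma\gamma\sigma\in\Gamma$ is non-trivial. As $\Gamma$ is residually finite, it has a finite index normal subgroup $K$,
normalized by $\sigma$, that contains none of these elements. If $\gamma\in WK$, then $\gamma^{-1}\sigma\gamma\sigma\in K$. Hence
$WK\cap\Omega\subset W$.

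If $\gamma\in WK$ and $d(P,\gamma P)<R$, then the double coset $W\gamma W$ meets $\Omega$, and so $\gamma\in W$. The intersection of
$WK$, $\ker\chi$ and the three groups $\psi_f^{-1}(\Lambda_f)$ has the required properties.
\end{proof}

For such a $\Gamma'$, let $\mathcal P$ be the set of $\Gamma'$-translates of $P$. For $p\in\mathcal P$, let $\Delta_p$ be its stabilizer
in $\Gamma'$, which is a conjugate of $\Delta$. Let $N$ be the normal subgroup generated by the $\Delta_p$, and define
\[
G=\Gamma'/N\ ,\qquad Z=B/\Gamma'\ .
\]
The sphere $T$ is embedded in the normal projective surface $Z$.

\subsection{The normal closure}

\begin{lem}\label{l:free}
If $R$ is large enough, then $G$ is word hyperbolic, and $N$ is the free product of the groups $\Delta_p$, with $p$ running over a suitable
set of representatives for the $N$-orbits in $\mathcal P$.
\end{lem}

We use the following result of Dahmani, Guirardel and Osin~\cite[Theorem~5.3 and Proposition~5.28]{DGO}. Let a group act by isometries
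on a geodesic $\delta$-hyperbolic space. Suppose we are given an invariant set of points $c$, called apices, and subgroups $G_c$ fixing
$c$, with $G_{gc}=gG_cg^{-1}$. The family is \emph{very rotating} if, whenever $g\in G_c\setminus\{1\}$,
\begin{equation}\label{eq:rot}
d(x,c),\,d(y,c)\in[20\delta,40\delta]\quad\text{and}\quad d(gx,y)\leq15\delta\ ,
\end{equation}
every geodesic from $x$ to $y$ contains $c$. There is a number $\rho=\rho(\delta)\geq200\delta$ with the following property. If the family
is very rotating and distinct apices are at distance at least $\rho$, then the subgroup generated by the $G_c$ is the free product of
some of them, and the quotient of the space by this subgroup is hyperbolic.

\begin{proof}[Proof of Lemma~\ref{l:free}]
For $s>0$ and $p\in\mathcal P$, let $U_p$ be the closed $s$-neighborhood of $p$. It is convex. Define a graph $\K$, with edges of length
one, as follows. The vertices are the points of $B$, together with an apex $c_p$ for each $p\in\mathcal P$. Two points of $B$ are joined
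if their distance is at most one, and $c_p$ is joined to every point of $U_p$.

The graph $\K$ is $\delta$-hyperbolic for a constant $\delta\geq1$ that is independent of $s$, $R$ and $\Gamma'$. To prove this, put
$\bar x=x$ for $x\in B$, and choose $\bar c_p\in p$. For vertices $x,y$, let $L(x,y)$ be the connected subgraph spanned by $x$, $y$ and the
points of the geodesic $[\bar x,\bar y]\subset B$. Triangles in $B$ are thin, so $L(x,y)$ lies in the $h$-neighborhood of
$L(x,z)\cup L(z,y)$, for a universal constant $h\geq3$. If $d(x,y)\leq1$, then $L(x,y)$ has diameter at most $3$, by the convexity of the
$U_p$. By Bowditch's criterion~\cite[Proposition~3.1]{Bow}, these two properties imply hyperbolicity, with a constant depending only
on $h$.

Next we choose $s$ so that
\begin{equation}\label{eq:disp}
d_B(x,gx)>100\delta\quad\text{whenever $g\in\Delta\setminus\{1\}$ and $d_B(x,P)\geq s$}\ .
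\end{equation}
If this were impossible, there would be points $x_n$ with $d_B(x_n,P)\to\infty$, moved at most $100\delta$ by non-trivial elements
$g_n\in\Delta$. After conjugating, we may assume that the projections of the $x_n$ to $P$ stay in a compact set. The projection does not
increase distances, so only finitely many $g_n$ occur. A subsequence of the $x_n$ then converges to a point of
$\partial B\setminus\partial P$ fixed by a non-trivial element of $\Delta$. By~\ref{ss:real} there is no such point.

Now take $R\geq\rho(\delta)+2s$. Distinct sets $U_p$ are at distance at least $\rho$ in $B$, so distinct apices are at distance at least
$\rho$ in $\K$. We check that the groups $\Delta_p$ form a very rotating family. Suppose that~\eqref{eq:rot} holds for $c=c_p$, and that
some geodesic from $x$ to $y$ misses $c$. Follow it by a geodesic from $y$ to $gx$. This gives a path of length at most $95\delta$ from $x$
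to $gx$ that misses $c$. It stays within $135\delta$ of $c$, so it misses the other apices as well. The point $x$ lies on an edge with
both ends in $B$. If $x_0$ is one of them, then $d_B(x_0,gx_0)\leq95\delta+2$. But $d(x_0,c)\geq20\delta-1>1$, so $x_0\notin U_p$. This
contradicts~\eqref{eq:disp}.

Thus $N$ is the free product of the $\Delta_q$ for $q$ in some subset $\mathcal S\subset\mathcal P$. Distinct factors are not conjugate in
$N$, so $\mathcal S$ meets each $N$-orbit at most once. Given $p\in\mathcal P$, a non-trivial rotation in $\Delta_p$ has finite order, and
therefore lies in $\Delta_{nq}$ for some $n\in N$ and $q\in\mathcal S$. Its unique fixed point lies on both $p$ and $nq$, whence $p=nq$.
So $\mathcal S$ meets every orbit.

Finally, the sets $U_p/\Delta_p$ are compact and mutually isometric, so the hyperbolic space $\K/N$ is quasi-isometric to $B/N$. The group
$G$ acts properly and cocompactly on $B/N$, and is therefore word hyperbolic.
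\end{proof}

From now on, $R$ and $\Gamma'$ are fixed as in this lemma. We also fix a torsion-free normal subgroup $\Gamma_0\subset\Gamma'$ of finite
index, whose images under $\psi_u$ and $\psi_v$ lie in $\pi_1(C)\subset\Lambda$. Then $M=B/\Gamma_0$ is a smooth projective surface, and
$Z=M/\Phi$ for the non-trivial finite group $\Phi=\Gamma'/\Gamma_0$.

\subsection{Projectivity}\label{ss:proj}

We use a variant of Serre's construction of projective varieties with finite fundamental group, compare~\cite{HW}. Let $E$ be the sum of
three copies of the regular representation of $\Phi$. Each non-trivial element of $\Phi$ has fixed points in $\PP(E)$, and they form a
set of codimension at least three. Consider the normal projective variety
\[
A=(M\times\PP(E))/\Phi=(B\times\PP(E))/\Gamma'\ ,
\]
which has quotient singularities and maps onto $Z$. The image $\Xi\subset A$ of the points with non-trivial stabilizer is a closed
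subvariety of codimension at least three. Write $\Xi=\Xi_1\sqcup\Xi_2$, where $\Xi_1$ is the part lying over $T$. An element of
$\Gamma'\setminus\{1\}$ that fixes a point at distance less than $R/2$ from $P$ belongs to $\Delta$, and then the point lies on $P$. Hence
both $\Xi_1$ and $\Xi_2$ are closed.

The preimage of $A\setminus\Xi_2$ in $B\times\PP(E)$ is simply connected. By Armstrong's theorem~\cite{Arm}, $\pi_1(A\setminus\Xi_2)$ is
the quotient of $\Gamma'$ by the subgroup generated by the elements that have a fixed point in this preimage. These are the rotations in
the groups $\Delta_p$, and they generate $N$. So $\pi_1(A\setminus\Xi_2)=G$.

Resolve the singularities of $A$ along $\Xi_1$ by blowing up, leaving the rest of $A$ unchanged. We obtain a projective variety $A'$ such
that $A'\setminus\Xi_2$ is smooth. Resolving quotient singularities does not change the fundamental group~\cite[Theorem~7.8]{Kol}, so
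$\pi_1(A'\setminus\Xi_2)=G$. Let $X\subset A'$ be a general linear section of dimension two. It misses $\Xi_2$ and is smooth. A general
hyperplane section of a smooth quasi-projective variety of dimension at least three has the same fundamental
group~\cite[Theorem~1.1.3]{HL}, so $\pi_1(X)=G$.

By construction there is a surjective morphism $\varphi\colon X\to Z$, and it lifts to a $G$-equivariant map from the universal covering of
$X$ to $B/N$.

\subsection{The cohomology of the group}\label{ss:coh}

A group acting properly on a contractible complex has the same real homology as the quotient. Thus $H_*(B/N)=H_*(N)$ and
$H_*(p/\Delta_p)=H_*(\Delta_p)$. The preimage of $T$ in $B/N$ is a disjoint union of spheres $p/\Delta_p$, one for each $N$-orbit in
$\mathcal P$. By Lemma~\ref{l:free}, the inclusion of this union into $B/N$ induces an isomorphism on homology in all positive degrees.
Collapsing each sphere to a point therefore gives an $\R$-acyclic complex. The group $G$ acts on it with finite stabilizers, and the
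quotient is the space $Z/T$ obtained from $Z$ by collapsing $T$. This gives a ring isomorphism $H^*(G)=H^*(Z/T)$.

Since $T$ is a two-sphere, the collapsing map identifies
\begin{equation}\label{eq:coh}
H^1(G)=H^1(Z)\ ,\quad H^2(G)=\ker\bigl(H^2(Z)\to H^2(T)\bigr)\ ,\quad H^4(G)=H^4(Z)=\R\ ,
\end{equation}
compatibly with cup products. The same holds with rational coefficients. By the last sentence of~\ref{ss:proj}, the natural map
$H^2(G)\to H^2(X)$ is the restriction of $\varphi^*$.

Let $Q$ be the cup product form on $H^2(G)$, defined by the complex orientation of $Z$. We write $b_2^+(G)$ for the maximal dimension of a
subspace on which $Q$ is positive definite.

\begin{lem}\label{l:even}
The number $b_2^+(G)$ is even.
\end{lem}
\begin{proof}
We have $H^2(Z)=H^2(M)^\Phi$. This is a Hodge substructure of $H^2(M)$ containing the K\"ahler class. By the Hodge index theorem, the
intersection form on it is non-degenerate, with odd positive index $2\dim H^{2,0}(M)^\Phi+1$.

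The preimage $T_0\subset M$ of $T$ is a disjoint union of embedded closed Lagrangian surfaces of genus at least two. Orient it by pulling
back an orientation of $T$, and let $\tau\in H^2(M;\Q)^\Phi$ be its Poincar\'e dual. By~\eqref{eq:coh},
\begin{equation}\label{eq:perp}
H^2(G)=\tau^\perp\subset H^2(M)^\Phi\ .
\end{equation}
The complex structure $J$ identifies the tangent bundle of $T_0$ with its normal bundle. This identification reverses the orientation,
because $(e_1,e_2,Je_1,Je_2)$ is a negatively oriented frame of $M$. Hence $\tau^2$ is the negative of the Euler characteristic of $T_0$,
and so $\tau^2>0$. Passing to $\tau^\perp$ lowers the positive index by one.
\end{proof}

Call a non-zero class $F\in H^2(G)$ a \emph{fiber class} if there are $a_1,b_1,a_2,b_2\in H^1(G)$ with
\begin{equation}\label{eq:fiber}
F=a_1b_1=a_2b_2\ ,\qquad a_1a_2=b_1a_2=0\ .
\end{equation}
For $f=u,v,t$, the map $\tilde f$ induces a holomorphic map from $Z$ to the genus two curve $\Sigma_f=\HH/\Lambda_f$. Pull back a
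symplectic basis of $H^1(\Sigma_f)$. By~\eqref{eq:coh}, this gives classes in $H^1(G)$ satisfying~\eqref{eq:fiber}, where $F=F_f$ is the
pullback of the orientation class of $\Sigma_f$. Any two of $u,v,t$ map $S$ onto $\PP^1\times\PP^1$, so $Z\to\Sigma_f\times\Sigma_{f'}$ is
surjective for $f\neq f'$. Its degree is $Q(F_f,F_{f'})$, which is therefore positive. Thus $F_u,F_v,F_t$ are three fiber classes with
pairwise positive products.

\subsection{The main argument}

In view of Lemma~\ref{l:even}, the assertion about $H^2(G;\Q)$ in part~(1) of Theorem~\ref{t:main1} is a consequence of the following
result, which applies to an arbitrary group.

\begin{thm}\label{t:main2}
Let $G$ be a group with $H^4(G)=\R$, and let $Q$ be the resulting cup product form on $H^2(G)$. Assume that there are fiber classes
$F_1,F_2,F_3$ with $Q(F_i,F_j)>0$ for $i\neq j$. If $G$ is the fundamental group of a compact K\"ahler manifold $Y$, and $H^2(G)$ is a Hodge
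substructure of $H^2(Y)$, then $b_2^+(G)$ is odd.
\end{thm}
\begin{proof}
We regard $H^1(G)$ and $H^2(G)$ as subspaces of $H^*(Y)$ via the classifying map. A fiber class has square zero, so any two of the $F_i$
are linearly independent. In particular, $Y$ has complex dimension $n\geq2$.

We first show that every fiber class $F$ has type $(1,1)$. Let $\alpha_1,\beta_1,\alpha_2$ be the holomorphic one-forms that are the
$(1,0)$-parts of the classes $a_1,b_1,a_2$ in~\eqref{eq:fiber}. Taking $(2,0)$-parts of the relations gives
$\alpha_1\wedge\alpha_2=\beta_1\wedge\alpha_2=0$. These are identities of forms, since an exact holomorphic form on $Y$ vanishes. As
$a_2b_2\neq0$, we have $\alpha_2\neq0$. So $\alpha_1$ and $\beta_1$ are pointwise proportional to $\alpha_2$ on a dense open set; in other
words, the part of the Albanese map given by these three forms has rank one. Hence $\alpha_1\wedge\beta_1=0$. This is the $(2,0)$-part of
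the real class $F$, which is therefore of type $(1,1)$.

Let $\omega$ be a K\"ahler class, and put $q(x,y)=\int_Y x\,y\,\omega^{n-2}$ for $x,y\in H^2(Y)$. By the Hodge--Riemann relations, $q$ is
positive definite on the real part of $H^{2,0}\oplus H^{0,2}$, it has signature $(1,h^{1,1}-1)$ on $H^{1,1}_\R$, and these two spaces are
orthogonal. The cup product of two classes from $H^2(G)$ factors through $H^4(G)=\R$. Thus there is a real number $\lambda$ with
\[
q=\lambda Q\quad\text{on } H^2(G)\ .
\]

The $F_i$ are pairwise independent null vectors in the Lorentzian space $H^{1,1}_\R$. Choose signs $\epsilon_i$ so that the
$\epsilon_iF_i$ lie in the closure of the same component of the positive cone. Then $\epsilon_i\epsilon_j\,q(F_i,F_j)>0$ for $i\neq j$.
Multiplying these three inequalities, we find
\[
\lambda^3\,Q(F_1,F_2)\,Q(F_2,F_3)\,Q(F_1,F_3)>0\ .
\]
So $\lambda>0$, and $b_2^+(G)$ is the positive index of $q$ on $H^2(G)$.

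By assumption, $H^2(G)$ is the orthogonal sum of its intersections $V_1$ with $H^{1,1}_\R$ and $V_2$ with $H^{2,0}\oplus H^{0,2}$. The
space $V_2$ is positive definite and of even dimension. The positive index of $V_1$ is at most one, and it equals one because $F_1+F_2$
has positive square. Hence $b_2^+(G)$ is odd.
\end{proof}

The image of $H^2(G;\Q)$ and the span of the spherical classes are each other's annihilators, so one of them is a Hodge substructure if
and only if the other is. Together with Lemma~\ref{l:free} and~\ref{ss:proj}, this proves all of Theorem~\ref{t:main1} except part~(2).

\subsection{An alternative argument}\label{ss:alt}

The preceding argument uses only the cohomology ring of $G$, and for this reason applies to every $Y$. For the particular surface $X$
one can use the period~\eqref{eq:period} instead. This second argument also works in \'etale cohomology.

The maps $\tilde u$ and $\tilde v$ induce a morphism $h\colon M\to C\times C$. Let $\theta$ be the exterior product of $\alpha$ with itself,
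a holomorphic two-form on $C\times C$ with $h^*\theta=\eta$. The form $\eta$ is $\Gamma'$-invariant, and $T_0\to T$ has degree $|\Phi|$. So
\eqref{eq:period} gives
\begin{equation}\label{eq:nonhodge}
\int_{C\times C}h_*\tau\wedge\theta=\int_{T_0}\eta=|\Phi|\int_T\eta\neq0\ .
\end{equation}
In particular, neither $h_*\tau$ nor $\tau$ is of type $(1,1)$.

The surface $Z$ satisfies rational Poincar\'e duality and $\varphi$ has non-zero degree, so $\varphi^*$ is injective. If the image of
$H^2(G)$ in $H^2(X)$ were a Hodge substructure, then by~\eqref{eq:perp} so would be $\tau^\perp\subset H^2(M)^\Phi$, and hence so would be its
orthogonal complement $\R\tau$. Then $\tau$ would be of type $(1,1)$, contradicting~\eqref{eq:nonhodge}.

Now suppose that the image of $H^2(G;\Q_\ell)$ in $H^2(X;\Q_\ell)$ is invariant under $\Aut(\C/k)$. We are free to enlarge the finitely
generated field $k$, so we may assume that $\varphi$, $h$ and $M\to Z$ are all defined over $k$. As before, the line spanned by $\tau$ in
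$H^2(M;\Q_\ell(1))$ is then Galois invariant. The Galois action preserves the intersection form on this space, and $\tau^2\neq0$, so $\tau$
is fixed up to sign. After a further extension of $k$, the class $\tau$ is fixed, and therefore so is
$h_*\tau\in H^2(C\times C;\Q_\ell(1))$.

By Faltings' theorem on homomorphisms of abelian varieties over finitely generated fields~\cite[Chapter~VI]{FW}, applied to the Jacobian
of $C$, every Galois fixed class in $H^2(C\times C;\Q_\ell(1))$ is a $\Q_\ell$-linear combination of divisor classes. The class $h_*\tau$
lies in $H^2(C\times C;\Q)$, so it is a rational combination of divisor classes. It is therefore of type $(1,1)$, which
contradicts~\eqref{eq:nonhodge}. This proves part~(2), and finishes the proof of Theorem~\ref{t:main1}.

\begin{thebibliography}{99}

\bibitem{AY} F.~Ap\'ery and M.~Yoshida, \emph{Pentagonal structure of the configuration space of five points in the real projective line},
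Kyushu J. Math. \textbf{52} (1998), 1--14.

\bibitem{Ara} D.~Arapura, \emph{Homomorphisms between K\"ahler groups}, in Topology of algebraic varieties and singularities,
Contemp. Math. \textbf{538}, Amer. Math. Soc., 2011, 95--111; arXiv:0908.0929.

\bibitem{Arm} M.~A.~Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group},
Proc. Cambridge Philos. Soc. \textbf{64} (1968), 299--301.

\bibitem{BG} C.~Bavard and \'E.~Ghys, \emph{Polygones du plan et poly\`edres hyperboliques}, Geom. Dedicata \textbf{43} (1992), 207--224.

\bibitem{Bow} B.~H.~Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. \textbf{269} (2014), 269--280.

\bibitem{Cl} B.~Claudon, \emph{Remarques sur la cohomologie des groupes k\"ahl\'eriens nilpotents}, arXiv:0906.2606.

\bibitem{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on
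hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem{DM} P.~Deligne and G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy},
Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem{FW} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Aspects of Mathematics E6, Vieweg, 1984.

\bibitem{FM} K.~Fujiwara and J.~F.~Manning, \emph{CAT$(0)$ and CAT$(-1)$ fillings of hyperbolic manifolds},
J. Differential Geom. \textbf{85} (2010), 229--269.

\bibitem{HL} H.~A.~Hamm and L\^e D.~T., \emph{Lefschetz theorems on quasi-projective varieties},
Bull. Soc. Math. France \textbf{113} (1985), 123--142.

\bibitem{HW} W.~Hu and P.~Wu, \emph{Projective surfaces with infinite fundamental group and trivial profinite completion}, arXiv:2611.17847.

\bibitem{KPT} L.~Katzarkov, T.~Pantev and B.~To\"en, \emph{Schematic homotopy types and non-abelian Hodge theory},
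Compos. Math. \textbf{144} (2008), 582--632; arXiv:math/0107129.

\bibitem{Kol} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993), 177--215.

\bibitem{Kot} D.~Kotschick, \emph{K\"ahlerian three-manifold groups}, Math. Res. Lett. \textbf{20} (2013), 521--525.

\bibitem{Long} D.~D.~Long, \emph{Immersions and embeddings of totally geodesic surfaces}, Bull. London Math. Soc. \textbf{19} (1987), 481--484.

\bibitem{MS} L.~Mosher and M.~Sageev, \emph{Nonmanifold hyperbolic groups of high cohomological dimension}, preprint, 1997.

\bibitem{PP} D.~Panov and A.~Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. \textbf{22} (2012), 1814--1831.

\bibitem{Voi} C.~Voisin, \emph{Hodge structures on cohomology algebras and geometry}, Math. Ann. \textbf{341} (2008), 39--69.

\end{thebibliography}

\end{document}
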